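\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Birkhoff normal form up to the critical exponent: multiplicative potentials on tori and Klein--Gordon equations on Zoll manifolds}}
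\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
We consider solutions of size $\eps$ in $H^1(\T^d)$, $d\le4$, of the nonlinear Schr\"odinger equation with a multiplicative potential, for every odd power up to and including the energy-critical one. For almost every potential, of any size, we prove that each action is almost preserved for times $\eps^{-r}$, with $r$ arbitrarily large. We prove the same for the harmonic energies of the nonlinear Klein--Gordon equation on $\mathbb S^3$ and on all Zoll manifolds of dimension at most six. This answers a question of Bernier, Gr\'ebert and Rivi\`ere.
\end{abstract}

\tableofcontents

\section{Introduction}

On a compact domain, a linear dispersive equation is a family of uncoupled oscillators, each of which keeps its action forever. A nonlinearity couples them, and one asks for how long the actions of a solution of size $\eps\ll1$ survive. In the absence of resonances, the expected answer is longer than any power of $\eps^{-1}$. Two basic cases have remained open. The first is the Schr\"odinger equation on $\T^d$, $d\ge2$, with a potential $V(x)$. Since \cite{BG06}, the product $Vu$ has been replaced by a convolution $V*u$, even for very smooth solutions. The second is that of finite energy solutions in dimension $d\ge3$, where the energy space is far from being an algebra.

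In this article, we settle both cases in the energy space. We start from the idea of Bernier and Gr\'ebert \cite{BG22}, in the form used by Abou Khalil \cite{AK} for the quantum harmonic oscillator. If the small divisors involving a given mode are bounded below \emph{uniformly in all the other modes}, then that mode can be normalized without any smoothness, and the conserved energy controls the rest. We apply this idea to the flow map at a fixed time (Theorem \ref{thm:nf}), which removes the need for an algebra. We then prove the uniform bound for $-\Delta+V$ on $\T^d$ (Theorem \ref{thm:nr}), where the frequencies no longer accumulate on a lattice as they do in \cite{AK,BG22}.

\subsection{The models}

Throughout, the integer $q\ge3$ is the degree of the nonlinear part of the Hamiltonian, and
\begin{equation}\label{eq:range}
(d-2)q\le 2d .
\end{equation}
This is exactly the condition for $H^1\subset L^q$. Our first model is
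\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+V(x)u\pm|u|^{2p}u,\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{equation}
with $V\in\mathcal C^1(\T^d;\R)$, $p\in\N^*$ and $q=2p+2$. Condition \eqref{eq:range} allows every $p$ if $d\le2$, the cubic and quintic equations if $d=3$, and the cubic equation if $d=4$.

Our second model is posed on a Zoll manifold $\mathcal M$ of dimension $d\ge2$, that is, a closed smooth Riemannian manifold whose geodesics are all closed and of length $2\pi$:
\begin{equation}\label{KG}\tag{KG}
\partial_t^2\Psi=\Delta\Psi-V(x)\Psi-\mu\Psi+g(x)\Psi^{q-1},\qquad x\in\mathcal M.
\end{equation}
Here $\Psi$ is real, $\mu>0$, $g,V\in L^\infty(\mathcal M;\R)$ and $V\ge0$, the main case being $V=0$. Condition \eqref{eq:range} allows every $q$ if $d=2$, $q\le6$ if $d=3$, $q\le4$ if $d=4$, and $q=3$ if $d=5,6$. We use the unknown
\[
u=A^{1/2}\Psi+iA^{-1/2}\partial_t\Psi,\qquad A=(-\Delta+V+\mu)^{1/2}.
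\]

In both cases, let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta+V$, let $(\psi_j)$ be a real orthonormal basis of eigenfunctions, and let $u_j=\int u\psi_j$. We define the frequencies $w_j$ and a time $T$ by
\[
w_j=\lambda_j,\quad T=2\pi\quad\text{for \eqref{NLS}},\qquad\qquad
w_j=\sqrt{\lambda_j+\mu},\quad T=8\pi\quad\text{for \eqref{KG}}.
\]
The energy space $h$ is defined by the norm
\[
\|u\|^2=\sum_{j\ge1}\langle w_j\rangle|u_j|^2,
\]
which is equivalent to $\|u\|_{H^1}^2$ for \eqref{NLS} and to $\|\Psi\|_{H^1}^2+\|\partial_t\Psi\|_{L^2}^2$ for \eqref{KG}. For a finite set $S\subset\N^*$, and for $j\in(\N^*)^n$ and $\sigma\in\{\pm1\}^n$, we set
\[
J_S(u)=\sum_{k\in S}|u_k|^2,\qquad
\Omega_{j,\sigma}=\sum_{a}\sigma_aw_{j_a},\qquad
c_S(j,\sigma)=\sum_{a:\,j_a\in S}\sigma_a .
\]
We need the following version, modulo $2\pi/T$, of the strong non-resonance condition of \cite{AK,BG22}.

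\begin{defi}[Strong $S,r$ non-resonance]\label{def:nr}
The frequencies are strongly $S,r$ non-resonant, with constant $\beta\in(0,1]$, if for all $n\le r$, $j\in(\N^*)^n$ and $\sigma\in\{\pm1\}^n$,
\[
c_S(j,\sigma)\ne0\quad\Longrightarrow\quad|e^{iT\Omega_{j,\sigma}}-1|\ge\beta .
\]
\end{defi}

\subsection{Main results and comments}

Small data in $h$ give global solutions. We always mean the usual ones, obtained by a fixed point in a Strichartz space (see Section \ref{sec:main}).

Let $(e_k)_{k\ge1}$ enumerate the real trigonometric basis $1,\cos(n\cdot x),\sin(n\cdot x)$ of $\T^d$, and let $\pm n_k$ be the frequencies of $e_k$. We draw the potential as
\begin{equation}\label{eq:V}
V=\sum_{k\ge1}b_kg_ke_k,\qquad b_k>0,\qquad\sum_{k\ge1}\langle n_k\rangle b_k<\infty,
\end{equation}
where the weights $b_k$ are given and the $g_k$ are independent standard Gaussian variables. Almost surely $\sum\langle n_k\rangle b_k|g_k|<\infty$, so $V\in\mathcal C^1$.

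\begin{thm}\label{thm:nls}
Let $p\geq1$ satisfy $(d-2)p\le2$, and let $V$ be given by \eqref{eq:V}. Almost surely, there exists $\eps_0>0$ with the following property. For all $N,r\ge1$ there exists $C>0$ such that every solution of \eqref{NLS} with $\eps:=\|u(0)\|\le\eps_0$ satisfies
\[
|t|\le\eps^{-r}\quad\text{and}\quad j\le N\quad\Longrightarrow\quad\big||u_j(t)|^2-|u_j(0)|^2\big|\le C\eps^{2p+2}.
\]
\end{thm}

The spectral result behind this theorem holds in every dimension.

\begin{thm}\label{thm:nr}
Let $d\ge1$ and let $V$ be given by \eqref{eq:V}. Almost surely, the eigenvalues of $-\Delta+V$ on $\T^d$ are simple and strongly $\{j\},r$ non-resonant, with $T=2\pi$, for all $j,r\ge1$.
\end{thm}

For \eqref{KG} the eigenvalues may be multiple. We call \emph{window} a set $S=\{j:\lambda_-\le\lambda_j\le\lambda_+\}$, where $\lambda_-\le\lambda_+$ are eigenvalues, and we put
\[
\delta(S)=\min\Big(1,\min_{j\in S,\,k\notin S}|\lambda_j-\lambda_k|\Big),\qquad\kappa(S)=\frac{1+\lambda_+}{\delta(S)} .
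\]

\begin{thm}\label{thm:kg}
Assume \eqref{eq:range}. For almost all $\mu>0$, there exists $\eps_0>0$ with the following property. For all $r\ge1$ there exist $C>0$ and $\alpha=\alpha(r,q,d)$ such that every solution of \eqref{KG} with $\eps:=\|u(0)\|\le\eps_0$ satisfies, for every window $S$,
\[
|t|\le\eps^{-r}\quad\Longrightarrow\quad|J_S(u(t))-J_S(u(0))|\le C\kappa(S)^\alpha\eps^q .
\]
\end{thm}

For data with a fixed profile, all the modes are controlled together in the energy norm. Let $S_1,S_2,\dots$ be the sets of indices corresponding to the distinct frequencies $w_{S_1}<w_{S_2}<\cdots$.

\begin{cor}\label{cor:all}
In the setting of Theorem \ref{thm:nls} or \ref{thm:kg}, let $r\ge1$ and $u(0)=\eps\phi$. As $\eps\to0$, uniformly for $\phi$ in a compact subset of $h$,
\[
\sup_{|t|\le\eps^{-r}}\ \sum_{l\ge1}\langle w_{S_l}\rangle\,|J_{S_l}(u(t))-J_{S_l}(u(0))|=o(\eps^2).
\]
For \eqref{NLS}, the solution thus stays within $o(\eps)$, in $H^1$, of the torus $\{\sum_je^{i\theta_j}u_j(0)\psi_j:\theta_j\in\R\}$.
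\end{cor}

\noindent\textbf{Comments regarding the main results.}

\noindent-- The local theory gives no information on the actions beyond the time $\eps^{-(q-2)}$.

\noindent-- The energy-critical equations are included, for instance the quintic ones on $\T^3$ and $\mathbb S^3$. The loss $\eps^{-\nu}$ which appears in dimension two in \cite{BG22,BGRi} is removed.

\noindent-- The potential in \eqref{NLS} need not be small. Already on $\T^1$, the result of \cite{BG22} assumes that $V$ is even, and small in terms of $N$ and $r$.

\noindent-- For $V=0$, the spherical harmonics of degree $\ell$ on $\mathbb S^d$ form a window with $\kappa\simeq\langle\ell\rangle^2$. The same holds for the $\ell$-th spectral cluster of a Zoll manifold when $\ell$ is large. So Theorem \ref{thm:kg} contains the main theorem of \cite{BGRi}. Each eigenspace is also a window, so the action of every simple eigenvalue is almost preserved, even inside a cluster. We do not study which Zoll metrics have simple spectrum.

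\noindent-- Theorem \ref{thm:nr} is proved by compactness, and we obtain no bound on the growth of $C$ with $N$ in Theorem \ref{thm:nls}. We make no claim about higher Sobolev norms or supercritical powers.

\medskip
\noindent\textbf{Literature and related results.}

\noindent For solutions in $H^s$ with $s\ge s_0(r)$, stability over times $\eps^{-r}$ was proved in \cite{BG06} for convolution potentials on $\T^d$, and in \cite{BDGS} for the cluster energies of \eqref{KG}. Longer times, again for convolution potentials, are reached in \cite{FG,BGlow}. The almost global existence theorem of \cite{BBGI} covers \eqref{KG} on all compact manifolds, but also requires $s\ge s_0(r)$. For multiplicative potentials on $\T^d$ with $d\ge2$, the results we know on the actions of general solutions are the averaging theorems of \cite{Hu,HKM}. They concern smooth solutions and, in our scaling, times of order $\eps^{-2p}$.

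In the energy space, \cite{BG22} treats one-dimensional equations and the cubic equation on $\T^2$ with a convolution potential, and \cite{AK} treats the harmonic oscillator on $\R$. Bernier, Gr\'ebert and Rivi\`ere \cite{BGRi} treat \eqref{KG} on $\mathbb S^2$. They leave open the case of $\mathbb S^3$, pointing to the algebra property as an apparently unavoidable requirement, and they ask about individual actions on Zoll manifolds. Bernier, Gr\'ebert and Robert \cite{BGRo} went below the algebra threshold for the quintic equation on the circle, by combining Strichartz estimates with a normal form. They reach slightly super-polynomial times in $H^s(\T)$, $s>2/5$. Their argument uses a frequency truncation, whose error is paid for with subcritical regularity.

\subsection{Sketch of the proofs}

The classical procedure generates terms resembling $u^n$ with $n$ arbitrarily large, which make no sense in $H^1$ when $d\ge3$. We work instead with the map $\Phi:u(0)\mapsto u(T)$. In its Taylor expansion each occurrence of the nonlinearity comes with a time integral, so Strichartz estimates show that \emph{every} term is bounded on $h$. The linear part of $\Phi$ is $U=e^{-iTw}$, and the cohomological equation reads
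\[
U^{-1}\chi(Uu)-\chi(u)=L(u).
\]
Dividing coefficients by small divisors is not obviously a bounded operation on polynomials. However, the uniform gap of Definition \ref{def:nr} lets us write $\chi$ as an absolutely convergent sum of the conjugates $U^{-k}L(U^k\cdot)$, which all have the same norm. This is a discrete form of the method of Bhatia, Davis and McIntosh \cite{BDM} for Sylvester equations. We thus conjugate $\Phi$ to a map commuting, to high order, with the rotations generated by $J_S$, and we conclude by Noether's argument. Period maps are a classical tool in averaging theory: see \cite{CCMM} for Schr\"odinger equations, and \cite{BHL} for adiabatic invariants of maps obtained from a circle symmetry.

For Theorem \ref{thm:nr}, we show that modulo $\Z$ the eigenvalues accumulate only at eigenvalues of the potentials obtained by averaging $V$ over subtori. These potentials are familiar from spectral and semiclassical theory \cite{AM,BLM}, and our argument follows the method of limit operators \cite{LS}. A failure of strong non-resonance then yields one of countably many exact linear relations. We destroy each of them by perturbing $V$ without changing the averages involved. Rational independence of the eigenvalues for typical potentials goes back to Kappeler and Kuksin \cite{KK}; here we need independence from the accumulation points as well.

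\medskip
\noindent\textbf{Organization of the article.} Section \ref{sec:nr} proves non-resonance for both models. Section \ref{sec:ham} introduces a class of symplectic maps and solves the cohomological equation. Section \ref{sec:nf} contains the normal form, and Section \ref{sec:main} its dynamical consequences. A lemma on negligible sets is left to the Appendix.

\subsection{Notations}
\begin{itemize}
\item $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\langle f,g\rangle=\int f\bar g$.
\item $x\lesssim y$ means $x\le Cy$, where $C$ may depend on the equation and on the orders $n,r$, but never on $u$, $\eps$, $S$ or $\beta$.
\item $\cW$ is the space of real functions $V=\sum_{n\in\Z^d}\widehat V_ne^{in\cdot x}$ with norm $\sum|\widehat V_n|<\infty$. For a function on $\cW$, $\partial_k$ is the derivative in the direction $e_k$.
\item A subset of $\cW$ is \emph{negligible} if the potential \eqref{eq:V} almost surely avoids it.
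\item For $E\subset\Z^d$, $L^2_E$ is the space of functions in $L^2(\T^d)$ with Fourier support in $E$, and $\pi_E$ is the orthogonal projection onto it.
\end{itemize}

\section{Non-resonance condition}\label{sec:nr}

\subsection{Preliminaries on spectral analysis}

Fix $V\in\cW$. A subgroup $\Gamma\subset\Z^d$ is \emph{primitive} if $\Z^d/\Gamma$ has no torsion, or equivalently if $\Gamma=\Z^d\cap\operatorname{span}_\R\Gamma$. There are countably many such subgroups, and a strict inclusion between two of them lowers the rank. The letters $\Gamma,\Gamma'$ always denote primitive subgroups. We set
\[
V_\Gamma=\sum_{n\in\Gamma}\widehat V_ne^{in\cdot x},\qquad
U_\Gamma=e^{-2\pi i(-\Delta+V_\Gamma)},\qquad
\Sigma_\Gamma=\operatorname{spec}U_\Gamma,\qquad
\Sigma'_\Gamma=\bigcup_{\Gamma'\subsetneq\Gamma}\Sigma_{\Gamma'} .
\]
All the unitary operators $U_\Gamma$ act on $L^2(\T^d)$. We first describe them at high frequency.

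\begin{lem}\label{lem:dyson}
(i) $U_\Gamma$ commutes with $e^{ik\cdot x}$ for all $k\in\Gamma^\perp:=\{k\in\Z^d:k\cdot n=0\ \forall n\in\Gamma\}$.

(ii) Let $k_\nu\in\Z^d$ be such that, for each $n\in\Gamma$, the sequence $|k_\nu\cdot n|$ is bounded or tends to infinity. Let $\Gamma'$ be the primitive subgroup of those $n\in\Gamma$ for which it is bounded. Then $e^{-ik_\nu\cdot x}(U_\Gamma-U_{\Gamma'})e^{ik_\nu\cdot x}\to0$ strongly.
\end{lem}

\begin{proof}
The unitary operators $E_n(t)=e^{-it\Delta}e^{in\cdot x}e^{it\Delta}$ satisfy $e^{-ik\cdot x}E_n(t)e^{ik\cdot x}=e^{2itk\cdot n}E_n(t)$. Since $e^{2\pi i\Delta}=\id$, iterating Duhamel's formula gives
\[
e^{-ik\cdot x}U_\Gamma e^{ik\cdot x}f=\sum_{l\ge0}(-i)^l\!\!\sum_{n_1,\dots,n_l\in\Gamma}\!\!\widehat V_{n_1}\cdots\widehat V_{n_l}\int e^{2i\sum_at_ak\cdot n_a}E_{n_1}(t_1)\cdots E_{n_l}(t_l)f\,\dd t,
\]
where the integral is over $2\pi>t_1>\dots>t_l>0$. The series is dominated, independently of $k$, by the expansion of $e^{2\pi\|V\|_\cW}\|f\|_{L^2}$. The formula proves (i). In (ii), the difference consists of the terms with some $n_a\notin\Gamma'$, and each of them tends to $0$ by the Riemann--Lebesgue lemma.
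\end{proof}

\begin{lem}\label{lem:closed}
The set $\Sigma'_\Gamma$ is closed.
\end{lem}

\begin{proof}
Let $z_\nu\to z$ with $z_\nu\in\Sigma_{\Gamma_\nu}$ and $\Gamma_\nu\subsetneq\Gamma$. After extraction, the indicator functions of $\Gamma_\nu$ converge pointwise to that of a primitive subgroup $\Gamma'$. Being finitely generated, $\Gamma'$ is contained in $\Gamma_\nu$ for large $\nu$, so $\Gamma'\subsetneq\Gamma$. By Duhamel's formula and dominated convergence,
\[
\|U_{\Gamma_\nu}-U_{\Gamma'}\|_{\mathcal L(L^2)}\le2\pi\|V_{\Gamma_\nu}-V_{\Gamma'}\|_\cW\to0 .
\]
Hence $z\in\Sigma_{\Gamma'}$.
\end{proof}

\begin{lem}\label{lem:weyl}
Let $F\subset\Z^d$ be finite. If an orthonormal sequence $(f_\nu)$ in $L^2_{F+\Gamma}$ satisfies $\|(U_\Gamma-z)f_\nu\|_{L^2}\to0$, then $z\in\Sigma'_\Gamma$.
\end{lem}

\begin{proof}
Assume that $z\notin\Sigma'_\Gamma$. By Lemma \ref{lem:closed} and the spectral theorem, there is $\delta>0$ such that $\|(U_{\Gamma'}-z)f\|_{L^2}\ge2\delta\|f\|_{L^2}$ for all $f$ and all $\Gamma'\subsetneq\Gamma$. Let $\cQ\subset\Z^d$ be a finite cube. We claim that, for all but finitely many $k\in F+\Gamma-\cQ$,
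\begin{equation}\label{eq:local}
\|(U_\Gamma-z)f\|_{L^2}\ge\delta\|f\|_{L^2}\qquad\text{for all }f\in L^2_{k+\cQ}.
\end{equation}
Otherwise \eqref{eq:local} fails along a sequence $k_\nu\to\infty$ which stays at a bounded distance from $\Gamma$. After a diagonal extraction, Lemma \ref{lem:dyson}(ii) applies. The orthogonal projection of $k_\nu$ on $\operatorname{span}_\R\Gamma$ is unbounded, so $\Gamma'\ne\Gamma$. Strong convergence is uniform on the unit sphere of the finite-dimensional space $L^2_\cQ$. Thus \eqref{eq:local} holds at $k_\nu$ for large $\nu$, a contradiction.

To glue these estimates, consider the isometry
\[
\mathcal T:L^2\to\ell^2(\Z^d;L^2),\qquad\mathcal Tf=\big(|\cQ|^{-1/2}\pi_{k+\cQ}f\big)_{k\in\Z^d}.
\]
We let operators on $L^2$ act componentwise on $\ell^2(\Z^d;L^2)$. Then $\mathcal T$ commutes with $e^{it\Delta}$. By Plancherel's identity, the commutator of $\mathcal T$ with $e^{in\cdot x}$ has norm $(|\cQ\triangle(\cQ+n)|/|\cQ|)^{1/2}$, where $\triangle$ is the symmetric difference. Duhamel's formula gives
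\[
\|\mathcal TU_\Gamma-U_\Gamma\mathcal T\|\le2\pi\sum_n|\widehat V_n|\Big(\frac{|\cQ\triangle(\cQ+n)|}{|\cQ|}\Big)^{1/2}\le\frac\delta2
\]
if $\cQ$ is large enough. The $k$-th component of $\mathcal Tf_\nu$ vanishes unless $k\in F+\Gamma-\cQ$. The finitely many components excluded in \eqref{eq:local} tend to $0$, because $f_\nu\rightharpoonup0$. Therefore
\[
\|(U_\Gamma-z)f_\nu\|_{L^2}\ge\|(U_\Gamma-z)\mathcal Tf_\nu\|_{\ell^2(L^2)}-\delta/2\ge\delta/2-o(1),
\]
which contradicts the hypothesis.
\end{proof}

We can now locate the accumulation points of the eigenvalues modulo $\Z$.

\begin{prop}\label{prop:limit}
Every limit point of the sequence $(e^{-2\pi i\lambda_j(V)})_{j\ge1}$ equals $e^{-2\pi i\lambda_l(V_\Gamma)}$ for some $l\ge1$ and some $\Gamma\ne\Z^d$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:weyl}, a limit point belongs to $\Sigma'_{\Z^d}$. By induction on the rank, it is enough to prove that any $z\in\Sigma_\Gamma\setminus\Sigma'_\Gamma$ is of the form $e^{-2\pi i\lambda_l(V_\Gamma)}$.

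The space $L^2$ is the orthogonal sum of the spaces $L^2_{k+\Gamma}$, $k\in\Z^d/\Gamma$, and these reduce $-\Delta+V_\Gamma$. By Lemma \ref{lem:dyson}(i), the restriction of $U_\Gamma$ to $L^2_{k+\Gamma}$ depends, up to unitary equivalence, only on $k$ modulo $\Gamma+\Gamma^\perp$. This subgroup has finite index. Hence $\Sigma_\Gamma$ is the spectrum of the restriction of $U_\Gamma$ to $L^2_{F+\Gamma}$, for some finite $F$. That space has an orthonormal basis of eigenfunctions of $-\Delta+V_\Gamma$. If $z$ were not of the stated form, it would be a limit of eigenvalues of $U_\Gamma$ along a subsequence of this basis, and Lemma \ref{lem:weyl} would give $z\in\Sigma'_\Gamma$.
\end{proof}

\begin{rem}
Such limit points do occur. Let $\Gamma$ have rank $d-1$, let $0\ne k\in\Gamma^\perp$, and let $f$ be an eigenfunction of $-\Delta+V_\Gamma$. By Lemma \ref{lem:dyson}, $e^{i\nu k\cdot x}f$ is a Weyl sequence for $U_{\Z^d}$. So every $\lambda_l(V_\Gamma)$ is a limit point modulo $\Z$.
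\end{rem}

\subsection{Non-resonance condition on the torus}

We use standard perturbation theory \cite{Ka}. A simple eigenvalue $\lambda_j$ is a real-analytic function of $V\in\cW$, and
\begin{equation}\label{eq:pert}
\lambda_j(V+tW)=\lambda_j+t\int W\psi_j^2-t^2\langle\mathcal R_jW\psi_j,W\psi_j\rangle+O(t^3),
\end{equation}
where $\mathcal R_j$ is the inverse of $-\Delta+V-\lambda_j$ on $\psi_j^\perp$, extended by $\mathcal R_j\psi_j=0$. For a multiple eigenvalue, the first order variations are the eigenvalues of the compression of $W$ to the eigenspace.

\begin{lem}\label{lem:simple}
Almost surely, all the eigenvalues of $-\Delta+V$ are simple.
\end{lem}

\begin{proof}
For $j<j'$ and $k\ge1$, let $B_{j,j',k}$ be the Borel set of potentials such that $\lambda_{j-1}<\lambda_j=\lambda_{j'}<\lambda_{j'+1}$ (with $\lambda_0=-\infty$) and the compression of $e_k$ to this eigenspace is not scalar. The eigenvalue splits at first order in the direction $e_k$. So $B_{j,j',k}$ meets every line parallel to $e_k$ in isolated points, and is negligible by Lemma \ref{lem:null}(i).

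These sets cover all potentials with a multiple eigenvalue. Indeed, if the compressions of all the $e_k$ were scalar, two real orthonormal functions $\psi,\psi'$ of the eigenspace would satisfy $\psi\psi'=0$ and $\psi^2=\psi'^2$, which is impossible.
\end{proof}

Next, we compute the second variation in a rapidly oscillating direction. For a real smooth $\varphi$, integration by parts gives
\begin{equation}\label{eq:gs}
\int|\nabla(\varphi\psi_j)|^2+\int(V-\lambda_j)\varphi^2\psi_j^2=\int|\nabla\varphi|^2\psi_j^2 .
\end{equation}

\begin{lem}\label{lem:exp}
Let $V$ and $\varphi$ be real and smooth, let $\lambda_j$ be simple, and set $a=\varphi\psi_j$. As $|\eta|\to\infty$ in $\Z^d$,
\[
\langle\mathcal R_j(e^{i\eta\cdot x}a),e^{i\eta\cdot x}a\rangle=\frac1{|\eta|^2}\int\varphi^2\psi_j^2-\frac1{|\eta|^4}\int|\nabla\varphi|^2\psi_j^2+\frac4{|\eta|^6}\int|\eta\cdot\nabla a|^2+O(|\eta|^{-5}).
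\]
\end{lem}

\begin{proof}
Let $\mathcal D=-2i\eta\cdot\nabla-\Delta+V-\lambda_j$ and $b=\sum_{l=0}^4(-1)^l|\eta|^{-2l-2}\mathcal D^la$. Since $\mathcal D^la=O(|\eta|^l)$ in every Sobolev space,
\[
(-\Delta+V-\lambda_j)(e^{i\eta\cdot x}b)=e^{i\eta\cdot x}(|\eta|^2+\mathcal D)b=e^{i\eta\cdot x}a+O_{L^2}(|\eta|^{-5}).
\]
Moreover $\langle e^{i\eta\cdot x}b,\psi_j\rangle$ decays faster than any power of $|\eta|$. Applying $\mathcal R_j$, we find that the quantity to compute is $\langle b,a\rangle+O(|\eta|^{-5})$. The terms $l=3,4$ are $O(|\eta|^{-5})$. As $a$ is real, \eqref{eq:gs} gives $\langle\mathcal Da,a\rangle=\int|\nabla\varphi|^2\psi_j^2$, while $\langle\mathcal D^2a,a\rangle=\|\mathcal Da\|_{L^2}^2=4\int|\eta\cdot\nabla a|^2+O(1)$.
\end{proof}

Let $O_N\subset\cW$ be the open set on which $\lambda_1,\dots,\lambda_N$ are simple. The next proposition shows that a linear combination of these eigenvalues can be moved while finitely many averages $V_\Gamma$ are kept fixed.

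\begin{prop}\label{prop:move}
Let $\cY$ be a non-empty finite union of primitive subgroups different from $\Z^d$. Let $\ell\in\R^N\setminus\{0\}$ and $f=\sum_{j\le N}\ell_j\lambda_j$. Then the set
\[
Z=\{V\in O_N:\ \partial_kf(V)=0\text{ for all $k$ such that }n_k\notin\cY\}
\]
is negligible.
\end{prop}

\begin{proof}
By Lemma \ref{lem:null}(ii), it suffices to show that $Z$ contains no non-empty open set $O$. Assume that it does. For $m\ge1$ set
\[
f_m=\frac1m\sum_{j\le N}\ell_j\lambda_j^m,\qquad\rho_m=\sum_{j\le N}\ell_j\lambda_j^{m-1}\psi_j^2,\qquad\text{so that}\qquad\dd f_m(V)(W)=\int W\rho_m .
\]
Let $(\mathrm H_m)$ be the statement that $\partial_kf_m=0$ on $O$ whenever $n_k\notin\cY$. We have assumed $(\mathrm H_1)$, and we claim that
\begin{equation}\label{eq:claim}
(\mathrm H_m)\quad\Longrightarrow\quad\rho_m=\rho_{m+1}=0\ \text{ for all }V\in O .
\end{equation}
The conclusion implies $(\mathrm H_{m+1})$, so all the $\rho_m$ vanish. Integrating, we get $\sum_j\ell_j\lambda_j^{m-1}=0$ for all $m\geq1$. Since the $\lambda_j$ are distinct, this forces $\ell=0$, a contradiction.

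It remains to prove \eqref{eq:claim}. By density and continuity, we may take $V\in O$ smooth. Let $\varphi$ be a real trigonometric polynomial, let $\xi\in\Z^d\setminus\cY$, and let $\eta=s\xi$ with $s\in\N^*$. The subgroups forming $\cY$ are primitive, so $\dist(\eta,\cY)\to\infty$ as $s\to\infty$. For large $s$, the functions $W=\varphi\cos(\eta\cdot x)$ and $W=\varphi\sin(\eta\cdot x)$ therefore have no frequency in $\cY$, and $(\mathrm H_m)$ gives $\dd^2f_m(V)(W,W)=0$ for both.

We add these two identities and use \eqref{eq:pert}. The operators $\mathcal R_j$ are real and symmetric, and $\int W\psi_j^2$ decays faster than any power of $s$. With $c_j=\ell_j\lambda_j^{m-1}$, we obtain
\[
\sum_jc_j\langle\mathcal R_j(e^{i\eta\cdot x}\varphi\psi_j),e^{i\eta\cdot x}\varphi\psi_j\rangle=O(s^{-5}).
\]
Now we apply Lemma \ref{lem:exp}. The coefficient of $s^{-2}$ gives $\int\varphi^2\rho_m=0$ for every $\varphi$, whence $\rho_m=0$ by polarization. The coefficient of $s^{-4}$ then gives
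\[
\sum_jc_j\int|\xi\cdot\nabla(\varphi\psi_j)|^2=0\qquad\text{for all }\xi\in\Z^d\setminus\cY .
\]
A polynomial which vanishes on $\Z^d$ outside finitely many hyperplanes is zero. So this quadratic form in $\xi$ is zero. Taking its trace and using \eqref{eq:gs},
\[
0=\sum_jc_j\int|\nabla(\varphi\psi_j)|^2=\int\big(|\nabla\varphi|^2-V\varphi^2\big)\rho_m+\int\varphi^2\rho_{m+1}=\int\varphi^2\rho_{m+1}.
\]
Hence $\rho_{m+1}=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:nr}}]
Consider the countably many relations
\begin{equation}\label{eq:rel}
\sum_{j\le N}\ell_j\lambda_j(V)=m+\sum_{a=1}^{n}\pm\lambda_{l_a}(V_{\Gamma_a}),
\end{equation}
where $\ell\in\Z^N\setminus\{0\}$, $m\in\Z$, $n\ge0$, $l_a\ge1$ and $\Gamma_a\ne\Z^d$. Write one of them as $f(V)=c(V)$, and set $\cY=\{0\}\cup\bigcup_a\Gamma_a$. Its solutions in $O_N$ lie in
\[
Z\ \cup\bigcup_{k:\,n_k\notin\cY}\{f=c,\ \partial_kf\ne0\}.
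\]
The function $c$ is continuous, and constant in the direction $e_k$ when $n_k\notin\cY$. So this set is negligible, by Proposition \ref{prop:move} and Lemma \ref{lem:null}(i). In view of Lemma \ref{lem:simple}, almost surely the spectrum is simple and no relation \eqref{eq:rel} holds.

Fix such a $V$, and suppose that strong $\{j_*\},r$ non-resonance fails for every $\beta$. Then there are $n\le r$, $\sigma\in\{\pm1\}^n$ and a sequence $j^\nu\in(\N^*)^n$ such that $c_{\{j_*\}}(j^\nu,\sigma)\ne0$ and $e^{2\pi i\Omega_{j^\nu,\sigma}}\to1$. After extraction, each index $j_a^\nu$ is constant or tends to infinity, and each $e^{-2\pi i\lambda_{j_a^\nu}}$ converges. We group the constant indices and apply Proposition \ref{prop:limit} to the others. In the limit we get a relation \eqref{eq:rel} with $\ell_{j_*}\ne0$, a contradiction.
\end{proof}

\subsection{Non-resonance condition on Zoll manifolds}

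On a Zoll manifold, each eigenvalue $\omega$ of $\sqrt{-\Delta}$ lies within $O(\langle\omega\rangle^{-1})$ of $\Z+\frac m4$, for a fixed integer $m$ \cite{CdV,We}. By the min-max principle, adding $V$ moves the eigenvalues of $-\Delta$ by at most $\|V\|_{L^\infty}$. Together with Weyl's law, this gives
\begin{equation}\label{eq:zoll}
\dist(w_j,\tfrac14\Z)\le C_\mu\langle\lambda_j\rangle^{-1/2},\qquad\#\{j:\lambda_j\le L\}\lesssim L^{d/2}\quad(L\ge1).
\end{equation}
The next proof combines the classical differentiation in the mass (see \cite{DS}) with the passage from weak to strong non-resonance of \cite[Proposition 2.1]{BG22}.

\begin{prop}\label{prop:zoll}
For almost all $\mu>0$ and all $r\ge1$, there is $\gamma>0$ such that, for every window $S$, the frequencies of \eqref{KG} are strongly $S,r$ non-resonant with constant $\gamma\kappa(S)^{-\alpha}$. The exponent $\alpha$ depends only on $r$ and $d$.
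\end{prop}

\begin{proof}
We fix $r$ and restrict $\mu$ to a compact interval $I\subset(0,\infty)$, on which the constants may depend. For $L\ge1$, call $(S,j,\sigma)$ \emph{$L$-admissible} if $j$ has length $n\le r$, $c_S(j,\sigma)\ne0$, $\kappa(S)\le L$ and $\lambda_{j_a}\le L$ for all $a$.

\smallskip\noindent$\bullet$ \textbf{Step 1}: a derivative in $\mu$ is large. Let $(S,j,\sigma)$ be $L$-admissible, and write $\Omega=\Omega_{j,\sigma}$ and $x_a=(\lambda_{j_a}+\mu)^{-1}$. Then $\partial_\mu^k\Omega=c_k\sum_a\sigma_ax_a^{k-1/2}$ with universal constants $c_k\ne0$. In particular, the derivatives of orders $1,\dots,n+1$ are $O(1)$.

Choose a smooth $\zeta$ equal to $1$ on $[\lambda_-,\lambda_+]$ and supported in $(\lambda_--\delta(S),\lambda_++\delta(S))$, with $|\zeta^{(k)}|\lesssim L^k$. The function $x\mapsto x^{-1/2}\zeta(x^{-1}-\mu)$ on $(0,1/\mu]$ vanishes for $x\le(L+\mu)^{-1}$, so its $k$-th derivative is $O(L^{3k+1})$. Let $\mathsf p$ be its interpolation polynomial at the distinct points among the $x_a$. It has degree less than $n$. Divided differences are bounded by derivatives, so Newton's formula shows that its coefficients are $O(L^{3n})$. Therefore
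\[
1\le|c_S(j,\sigma)|=\Big|\sum_a\sigma_ax_a^{1/2}\mathsf p(x_a)\Big|\lesssim L^{3r}\max_{1\le k\le n}|\partial_\mu^k\Omega| .
\]

\smallskip\noindent$\bullet$ \textbf{Step 2}: weak non-resonance. By Step 1, we can split $I$ into $O(L^{3r})$ intervals, on each of which $|\partial_\mu^k\Omega|\gtrsim L^{-3r}$ for a single $k\in\{1,\dots,r\}$. Recall the sublevel estimate \cite{CCW}: if $|f^{(k)}|\ge m>0$ on an interval, then the set where $|f|\le\eta$ has measure at most $C_k(\eta/m)^{1/k}$. Since $\Omega(I)$ has length $O(1)$, we deduce that
\[
|\{\mu\in I:\dist(\Omega,\tfrac14\Z)\le\eta\}|\lesssim L^{6r}\eta^{1/r}\qquad(0<\eta\le1).
\]
By \eqref{eq:zoll}, there are $O(L^{d(r+2)})$ $L$-admissible triples. We take $\eta=L^{-b}$ with $b=r(6r+d(r+2)+2)$, and apply the Borel--Cantelli lemma over the integers $L$. Admissibility is monotone in $L$. So for almost every $\mu\in I$ there is $\gamma_0>0$ such that, for all real $L\ge1$,
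\begin{equation}\label{eq:weak}
(S,j,\sigma)\text{ is $L$-admissible}\quad\Longrightarrow\quad\dist(\Omega_{j,\sigma},\tfrac14\Z)\ge\gamma_0L^{-b}.
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Step 3}: strong non-resonance. Let now $c_S(j,\sigma)\ne0$, with $j$ of length at most $r$ and no bound on its entries. Set $L_0=\kappa(S)$ and $L_{k+1}=C_1L_k^{2b}$, where $C_1\ge2$ is so large that $rC_\mu C_1^{-1/2}\le\gamma_0/2$. One of the intervals $(L_k,L_{k+1}]$, $0\le k\le r$, contains none of the $\lambda_{j_a}$. By \eqref{eq:zoll}, the terms with $\lambda_{j_a}>L_{k+1}$ contribute to $\Omega_{j,\sigma}$ a number within $\gamma_0L_k^{-b}/2$ of $\frac14\Z$. Their indices are not in $S$, so removing them leaves an $L_k$-admissible triple. By \eqref{eq:weak},
\[
\dist(\Omega_{j,\sigma},\tfrac14\Z)\ge\tfrac12\gamma_0L_k^{-b}\ge\tfrac12\gamma_0L_r^{-b}\gtrsim\kappa(S)^{-b(2b)^r}.
\]
Finally, $|e^{8\pi i\Omega}-1|\ge\dist(\Omega,\frac14\Z)$ for every real $\Omega$.
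\end{proof}

\section{Hamiltonian formalism}\label{sec:ham}

\subsection{Functional setting}

We regard $h$ as a real Hilbert space of sequences. Its dual $h'$ for the pairing $(u,v)=\Re\sum_j\overline{u_j}v_j$ is defined by the weights $\langle w_j\rangle^{-1}$. The symplectic form is $\omega(u,v)=(iu,v)$, and $|\omega(u,v)|\le\|u\|\|v\|$. A map is symplectic if its differential preserves $\omega$.

Let $\mathcal P_n$ be the Banach space of bounded homogeneous polynomial maps $F:h\to h$ of degree $n$. We identify $F$ with its symmetric $\R$-multilinear map, whose norm is denoted by $\|F\|$. If $D$ is a diagonal operator with entries of modulus one, we set $F^D=D^{-1}\circ F\circ D$. Then $\|F^D\|=\|F\|$. We shall take for $D$ the powers of
\[
U=\operatorname{diag}(e^{-iTw_j})\qquad\text{and the rotations}\qquad R_\theta=\operatorname{diag}(e^{i\theta\mathbf 1_S(j)}).
\]
We write $\langle F\rangle=\frac1{2\pi}\int_0^{2\pi}F^{R_\theta}\,\dd\theta$, and we call $F$ \emph{normalized} if it commutes with all the $R_\theta$, that is, if $F=\langle F\rangle$.

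\begin{defi}
A field $F\in\mathcal P_n$ is \emph{Hamiltonian} if
\[
\mathcal B_F(u,v,v'):=\omega(\dd F(u)v,v')+\omega(v,\dd F(u)v')
\]
vanishes for all $u,v,v'\in h$.
\end{defi}

Since $D$ is symplectic, we have
\begin{equation}\label{eq:cov}
\mathcal B_{F^D}(u,v,v')=\mathcal B_F(Du,Dv,Dv').
\end{equation}
The following lemma is the only place where the non-resonance condition is used.

\begin{lem}\label{lem:coh}
Assume that the frequencies are strongly $S,n+1$ non-resonant with constant $\beta$. Let $L\in\mathcal P_n$ be Hamiltonian, with $\langle L\rangle=0$. Then there is a Hamiltonian $\chi\in\mathcal P_n$ such that
\[
\chi^U-\chi=L\qquad\text{and}\qquad\|\chi\|\le3\beta^{-2}\|L\|.
\]
\end{lem}

\begin{proof}
Consider the periodic function
\[
f(\theta)=\frac{e^{-i\theta}-1}{\max(|e^{i\theta}-1|^2,\beta^2)}=\sum_{k\in\Z}f_ke^{ik\theta}.
\]
It is bounded by $\beta^{-1}$ and is $\beta^{-2}$-Lipschitz. By the Cauchy--Schwarz inequality and Parseval's identity, $\sum|f_k|\le\beta^{-1}+\frac\pi{\sqrt3}\beta^{-2}\le3\beta^{-2}$. The $f_k$ are real, since $f(-\theta)=\overline{f(\theta)}$. Hence
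\[
\chi:=\sum_{k\in\Z}f_kL^{U^k}
\]
converges in $\mathcal P_n$, obeys the stated bound, and is Hamiltonian by \eqref{eq:cov}.

We check the equation on coefficients. Let $(\delta_j)$ be the canonical basis. A field $F\in\mathcal P_n$ is determined by the numbers $F_{j,\sigma}$ defined by
\[
F(z_1\delta_{j_1},\dots,z_n\delta_{j_n})_{j_0}=\sum_{\sigma_1,\dots,\sigma_n=\pm1}F_{j,\sigma}\,z_1^{[\sigma_1]}\cdots z_n^{[\sigma_n]},\qquad z^{[1]}=z,\quad z^{[-1]}=\bar z .
\]
Here $j=(j_0,\dots,j_n)$, and we put $\sigma_0=-1$. Conjugation by $R_\theta$ multiplies $F_{j,\sigma}$ by $e^{i\theta c_S(j,\sigma)}$, and conjugation by $U$ multiplies it by $e^{-iT\Omega_{j,\sigma}}$. Thus
\[
(\chi^U-\chi)_{j,\sigma}=(e^{-iT\Omega_{j,\sigma}}-1)f(-T\Omega_{j,\sigma})L_{j,\sigma}.
\]
If $c_S(j,\sigma)=0$, then $L_{j,\sigma}=\langle L\rangle_{j,\sigma}=0$. Otherwise $|e^{-iT\Omega_{j,\sigma}}-1|\ge\beta$, and the factor in front of $L_{j,\sigma}$ equals $1$.
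\end{proof}

\subsection{Class of symplectic maps}

\begin{defi}[Class $\cA(K)$]
For $K\ge1$, $\cA(K)$ is the set of symplectic maps on the ball $\{\|u\|<1/K\}$ of the form
\[
F=D\circ\Big(\id+\sum_{n\ge q-1}F_n\Big),\qquad F_n\in\mathcal P_n,\quad\|F_n\|\le K^{n-1},
\]
where the linear part $D$ is diagonal with entries of modulus one.
\end{defi}

By restriction, these classes increase with $K$.

\begin{lem}\label{lem:class}
(i) If $F\in\cA(K)$ and $\|u\|\le1/(2K)$, then
\[
\|F(u)-Du\|\le2K^{q-2}\|u\|^{q-1}\le\|u\|\qquad\text{and}\qquad\|\dd F(u)\|_{\mathcal L(h)}\le4 .
\]

(ii) If $F\in\cA(K)$ and $F'\in\cA(K')$, then $F\circ F'\in\cA(K+K')$.

(iii) Let $\chi\in\mathcal P_n$ be Hamiltonian, with $n\ge q-1$ and $\|\chi\|\le K^{n-1}$. Then the maps $\phi_\chi^{\pm1}$ given by the flow of $\dot u=\chi(u)$ at times $\pm1$ belong to $\cA(2K)$. They are inverse to each other near $0$, and $\phi_\chi^{\pm1}(u)=u\pm\chi(u)+O(\|u\|^{n+1})$.
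\end{lem}

\begin{proof}
The norms of the homogeneous terms of $F$ are bounded by the coefficients of $m_K(x)=x/(1-Kx)$. Summing the series gives (i). Point (ii) follows from $m_K\circ m_{K'}=m_{K+K'}$.

For (iii), Picard iteration shows that for $|t|\le1$ the power series of $\phi_\chi^t$ is majorized by the time-one flow of $\dot x=K^{n-1}x^n$, namely
\[
x\big(1-(n-1)K^{n-1}x^{n-1}\big)^{-1/(n-1)}.
\]
As $1\le n-1\le2^{n-1}$, this series is majorized by $m_{2K}$. The flow is symplectic, because the time derivative of $\omega(\dd\phi_\chi^tv,\dd\phi_\chi^tv')$ is a value of $\mathcal B_\chi$. The last assertions hold for the flow of any field in $\mathcal P_n$, $n\geq2$.
\end{proof}

\section{Birkhoff normal form theorem}\label{sec:nf}

We can now normalize any analytic symplectic map with linear part $U$. No structure is required of its nonlinear terms, and no truncation is made.

\begin{thm}\label{thm:nf}
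Let $r\ge q-1$, and assume that the frequencies are strongly $S,r+1$ non-resonant with constant $\beta$. Let $\Phi\in\cA(K_0)$ have linear part $U$, and set $K=(25\beta^{-2})^rK_0$. There exist $\tau,G\in\cA(K)$, with linear parts $\id$ and $U$, such that the terms $G_n$ with $n\le r$ are normalized and
\begin{align}
\tau(\Phi(u))&=G(\tau(u))&&\text{for }\|u\|\le1/(4K),\label{eq:conj}\\
|J_S(G(u))-J_S(u)|&\lesssim K^r\|u\|^{r+2}&&\text{for }\|u\|\le1/(2K).\label{eq:noether}
\end{align}
\end{thm}

\begin{proof}
Let $K_n=(25\beta^{-2})^{n-q+1}K_0$. We prove by induction on $n\in\{q-1,\dots,r+1\}$ that there are $\tau,G\in\cA(K_n)$, with linear parts $\id$ and $U$, such that $\tau\circ\Phi=G\circ\tau$ near $0$ and $G_m$ is normalized for all $m<n$. For $n=q-1$ we take $\tau=\id$ and $G=\Phi$. Assume that the statement holds for some $n\le r$.

\smallskip\noindent$\bullet$ \textbf{Step 1}: the term $L=G_n-\langle G_n\rangle$ is Hamiltonian. The map $U^{-1}G=\id+\sum G_m$ is symplectic. Collecting the terms of degree $n-1$ in $u$ in this identity, we get
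\[
\mathcal B_{G_n}(u,v,v')=-\sum_{\substack{a+b=n+1\\a,b\ge q-1}}\omega(\dd G_a(u)v,\dd G_b(u)v').
\]
In the sum we have $a,b<n$, so $G_a$ and $G_b$ are normalized. The right-hand side is therefore unchanged when $R_\theta$ is applied to $u$, $v$ and $v'$. Averaging \eqref{eq:cov} gives $\mathcal B_{\langle G_n\rangle}=\mathcal B_{G_n}$, that is, $\mathcal B_L=0$.

\smallskip\noindent$\bullet$ \textbf{Step 2}: the cohomological equation. We have $\langle L\rangle=0$ and $\|L\|\le2K_n^{n-1}$. Lemma \ref{lem:coh} gives a Hamiltonian $\chi\in\mathcal P_n$ with
\[
\chi^U-\chi=L,\qquad\|\chi\|\le6\beta^{-2}K_n^{n-1}\le(6\beta^{-2}K_n)^{n-1}.
\]
By Lemma \ref{lem:class}(iii), $\phi_\chi^{\pm1}\in\cA(12\beta^{-2}K_n)$.

\smallskip\noindent$\bullet$ \textbf{Step 3}: the new variables. Set $\tau^\sharp=\phi_\chi^{-1}\circ\tau$ and $G^\sharp=\phi_\chi^{-1}\circ G\circ\phi_\chi^1$. Both belong to $\cA(K_{n+1})$ by Lemma \ref{lem:class}(ii), and $\tau^\sharp\circ\Phi=G^\sharp\circ\tau^\sharp$ near $0$. Expanding up to degree $n$, we find $G^\sharp_m=G_m$ for $m<n$, and
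\[
G_n^\sharp=G_n+\chi-\chi^U=\langle G_n\rangle .
\]
This completes the induction. At the last stage $K_{r+1}\le K$. Both sides of \eqref{eq:conj} are then analytic for $\|u\|<1/(2K)$ and agree near $0$, so they agree on that ball.

\smallskip\noindent$\bullet$ \textbf{Step 4}: almost conservation of $J_S$. Let $Y=\operatorname{diag}(i\mathbf 1_S(j))$ be the generator of $R_\theta$, so that $\dd J_S(u)v=-2\omega(Yu,v)$. A normalized field satisfies $YG_n(u)=\dd G_n(u)Yu$, and $Y$ commutes with $U$. Hence, for $\|u\|\le1/(2K)$, the defect $\mathcal E(u)=YG(u)-\dd G(u)Yu$ satisfies
\[
\|\mathcal E(u)\|\le\sum_{n>r}(n+1)K^{n-1}\|u\|^n\lesssim K^r\|u\|^{r+1}.
\]
Since $G$ is symplectic,
\[
\dd(J_S\circ G)(u)v=-2\omega\big(\dd G(u)Yu+\mathcal E(u),\dd G(u)v\big)=\dd J_S(u)v-2\omega(\mathcal E(u),\dd G(u)v).
\]
We use $\|\dd G(u)\|_{\mathcal L(h)}\le4$ and integrate along the segment from $0$ to $u$. This gives \eqref{eq:noether}.
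\end{proof}

\section{Proof of the main results}\label{sec:main}

We first deduce from known Strichartz estimates that the flow at time $T$ belongs to a class $\cA(K_0)$. Both equations read
\[
i\partial_tu=(A_0+B)u+\nabla P(u)=\nabla H(u),\qquad H(u)=\frac12\sum_jw_j|u_j|^2+P(u),
\]
with
\begin{align*}
A_0&=-\Delta,&B&=V,&P(u)&=\pm\frac1q\int|u|^q&&\text{for \eqref{NLS}},\\
A_0&=A,&B&=0,&P(u)&=-\frac1q\int g\,(A^{-1/2}\Re u)^q&&\text{for \eqref{KG}}.
\end{align*}
The operator $B$ is bounded on $h$. By \eqref{eq:range}, $P$ is a bounded polynomial on $h$. So $\nabla P(u)=\mathcal N(u,\dots,u)$ with $\mathcal N:h^{q-1}\to h'$ bounded, symmetric and $\R$-multilinear. We set
\[
\mathcal If(t)=\int_0^te^{-i(t-s)A_0}f(s)\,\dd s,\qquad\Pi_M=\mathbf 1_{[0,M]}(A_0).
\]

\begin{lem}\label{lem:str}
For $0<t_0\le1$ there is a Banach space $X\hookrightarrow\mathcal C_b([0,t_0);h)$ on which the $\Pi_M$ have norm at most $1$ and converge strongly to the identity, and such that
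\[
\|e^{-itA_0}\phi\|_X\lesssim\|\phi\|,\qquad\|\mathcal If\|_X\lesssim\|f\|_{L^1h},\qquad\|\mathcal I\mathcal N(u^1,\dots,u^{q-1})\|_X\lesssim\prod_a\|u^a\|_X .
\]
All the constants, including that of the embedding, are independent of $t_0$.
\end{lem}

\begin{proof}
For \eqref{NLS} we equip $h$ here with the equivalent $H^1$ norm.

For \eqref{KG}, and for \eqref{NLS} with $d\le2$, we take $\|u\|_X=\|u(0)\|_h+\|(i\partial_t-A_0)u\|_{L^1h}$. Only the last estimate needs a proof, and it suffices to bound $\mathcal N$ in $L^1h$. By Minkowski's inequality, Strichartz estimates for $e^{-itA_0}\phi$ extend to $X$.

For \eqref{NLS} with $d\le2$, we have $\|e^{it\Delta}\phi\|_{L^{2p}([0,1];L^\infty)}\lesssim\|\phi\|_{H^1}$, by \cite[Theorem 1]{BGT} and Sobolev embedding. We conclude by the Leibniz rule, placing the differentiated factor in $L^\infty H^1$ and the other $2p$ factors in $L^{2p}L^\infty$.

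For \eqref{KG}, H\"older's inequality reduces the matter to
\[
\|\Psi\|_{L^{q-1}([0,1];L^{2q-2})}\lesssim\|\phi\|,\qquad\Psi=A^{-1/2}\Re\,e^{-itA}\phi .
\]
If $d=2$, this is Sobolev embedding. If $3\le d\le6$, then $q-1\le m:=\frac{d+2}{d-2}$, and we use the Strichartz estimate on a closed manifold \cite{Kap,Ta}:
\[
\|\Psi\|_{L^m([0,1];L^{2m})}\lesssim\|\Psi(0)\|_{H^1}+\|\partial_t\Psi(0)\|_{L^2}+\|(\partial_t^2-\Delta)\Psi\|_{L^1([0,1];L^2)} .
\]
As $(\partial_t^2-\Delta)\Psi=-(V+\mu)\Psi$, the right-hand side is $O(\|\phi\|)$.

For \eqref{NLS} with $d=3,4$, we take the continuous functions in the space $X^1([0,t_0))$ of Herr, Tataru and Tzvetkov \cite{HTT1,HTT2}. Its norm is an $\ell^2$ sum over the Fourier modes, which gives the claim on $\Pi_M$. The embedding and the two linear estimates are in Section 2 of these papers. Moreover,
\[
\Big\|\mathcal I\Big(\prod_{a=1}^m\widetilde u^a\Big)\Big\|_{X^1}\lesssim\prod_{a=1}^m\|u^a\|_{X^1},\qquad\widetilde u^a\in\{u^a,\overline{u^a}\},
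\]
for $(d,m)=(3,5)$ by \cite[Proposition 4.1]{HTT1}, and for $(d,m)=(4,3)$ by \cite[Section 2]{HTT2}.\footnote{The estimate in \cite{HTT2} is conditional on an $L^4$ Strichartz bound for frequencies in a slab. As explained there, on $\T^4$ this bound follows by interpolation from a scale-invariant $L^a$ estimate with $a<4$. Such estimates hold for all $a>3$ by \cite{KV}.} The cubic case on $\T^3$ follows by taking two factors equal to the free solution $1$.
\end{proof}

\begin{prop}\label{prop:flow}
There exist $\eps_0>0$ and $C_0,K_0\ge1$, with $K_0\ge1/\eps_0$, such that every datum with $\|u(0)\|\le\eps_0$ gives a global solution $u\in\mathcal C(\R;h)$ with the following properties.

(i) $H$ is conserved, as is $\|u\|_{L^2}$ for \eqref{NLS}, and $\|u(t)\|\le C_0\|u(0)\|$ for all $t$.

(ii) $\|u(t)-e^{-itw}u(0)\|\le C_0\|u(0)\|^{q-1}$ for $0\le t\le T$.

(iii) The map $\Phi:u(0)\mapsto u(T)$ belongs to $\cA(K_0)$ and has linear part $U$.
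\end{prop}

\begin{proof}
Since $\|\mathcal IBu\|_X\lesssim t_0\|u\|_X$, we can fix $t_0$ such that $\mathcal IB$ has norm at most $1/4$. We also fix $t_1<t_0$ with $T/t_1\in\N^*$. For small $\phi$, the map
\begin{equation}\label{eq:fix}
u\longmapsto e^{-itA_0}\phi-i\mathcal I\big(Bu+\mathcal N(u,\dots,u)\big)
\end{equation}
is a $\frac12$-contraction of a small ball of $X$. It is polynomial in $(\phi,u)$. By the implicit function theorem, its fixed point is a real-analytic function of $\phi$, equal to $e^{-itw}\phi+O_X(\|\phi\|^{q-1})$.

Let $u_M$ be the fixed point of \eqref{eq:fix} followed by $\Pi_M$. It solves the finite-dimensional Hamiltonian system obtained by restricting $H$ to the range of $\Pi_M$, and $\|u_M-u\|_X\le2\|u-\Pi_Mu\|_X\to0$. The conservation laws therefore pass to $u$. Adding a multiple of $\|u\|_{L^2}^2$ to $H$ in the case of \eqref{NLS}, we obtain a conserved quantity
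\begin{equation}\label{eq:energy}
Q(u)+P(u),\qquad Q=\sum_lc_lJ_{S_l},\qquad c_l\simeq\langle w_{S_l}\rangle .
\end{equation}
It is comparable to $\|u\|^2$ near $0$. We can thus iterate the construction on intervals of length $t_1$, which gives (i) for $t\geq0$, and (ii). Negative times are obtained from the symmetry $u(t)\mapsto\overline{u(-t)}$.

The map $\Phi$ is analytic near $0$, as a finite composition of analytic maps. By (ii), it has the form and the bounds required in (iii), for some large $K_0$. It remains to see that it is symplectic. Let $v,v'$ be two directional derivatives of $u$ with respect to $\phi$. They belong to $\mathcal C([0,t_1];h)\cap\mathcal C^1([0,t_1];h')$ and solve $i\partial_tv=\dd\nabla H(u)v$. Hence
\[
\frac{\dd}{\dd t}\omega(v,v')=(i\partial_tv,v')-(v,i\partial_tv')=\dd^2H(u)(v,v')-\dd^2H(u)(v',v)=0.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm:nls} and \ref{thm:kg}}]
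We may take $r$ to be an integer. Set $r'=r+q-2$, and assume that the frequencies are strongly $S,r'+1$ non-resonant with constant $\beta$. We shall prove that, for $\eps=\|u(0)\|\le\eps_0$,
\begin{equation}\label{eq:final}
|t|\le\eps^{-r}\quad\Longrightarrow\quad|J_S(u(t))-J_S(u(0))|\lesssim K^{r'}\eps^q,\qquad K=(25\beta^{-2})^{r'}K_0 .
\end{equation}
Theorem \ref{thm:nls} then follows from Theorem \ref{thm:nr}, with $S=\{j\}$, and Theorem \ref{thm:kg} follows from Proposition \ref{prop:zoll}.

By time reversal, we may take $t\ge0$. If $C_0\eps>1/(4K)$, the left-hand side of \eqref{eq:final} is $O(\eps^2)=O(K^{q-2}\eps^q)$, and we are done. So assume that $C_0\eps\le1/(4K)$.

Apply Theorem \ref{thm:nf} to $\Phi$ at order $r'$, and set $v_k=\tau(u(kT))$. By Proposition \ref{prop:flow}(i), $\|u(kT)\|\le C_0\eps$ for all $k$. By \eqref{eq:conj} and Lemma \ref{lem:class}(i),
\[
v_{k+1}=G(v_k),\qquad\|v_k\|\le2C_0\eps\le\frac1{2K},\qquad\|v_k-u(kT)\|\lesssim K^{q-2}\eps^{q-1}.
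\]
For $k\le\eps^{-r}$, summing \eqref{eq:noether} gives
\[
|J_S(v_k)-J_S(v_0)|\lesssim\eps^{-r}K^{r'}\eps^{r'+2}=K^{r'}\eps^q .
\]
Next, $|J_S(u)-J_S(v)|\le\|u-v\|(\|u\|+\|v\|)$ for all $u,v\in h$. Hence
\[
|J_S(v_k)-J_S(u(kT))|\lesssim K^{q-2}\eps^q .
\]
Finally, the linear flow preserves $J_S$, so Proposition \ref{prop:flow}(ii) gives $|J_S(u(t))-J_S(u(kT))|\lesssim\eps^q$ for $kT\le t\le(k+1)T$. Adding these estimates proves \eqref{eq:final}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:all}}]
Split the form $Q$ of \eqref{eq:energy} as $Q_{\le N}+Q_{>N}$, according to whether $l\le N$ or $l>N$. Let $\eps$ be small and $|t|\le\eps^{-r}$. The theorems, applied with $r+1$, give
\[
\sum_{l\le N}c_l|J_{S_l}(u(t))-J_{S_l}(u(0))|\le C_N\eps^q .
\]
Since $Q+P$ is conserved, $Q(u(t))-Q(u(0))=O(\eps^q)$. Subtracting the low modes, we get $Q_{>N}(u(t))\le\eps^2Q_{>N}(\phi)+C'_N\eps^q$. Therefore
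\[
\sum_{l\ge1}c_l|J_{S_l}(u(t))-J_{S_l}(u(0))|\le2\eps^2Q_{>N}(\phi)+(C_N+C'_N)\eps^q .
\]
We divide by $\eps^2$, let $\eps\to0$ and then $N\to\infty$, noting that $Q_{>N}\to0$ uniformly on compact sets. The last assertion follows from $(a-b)^2\le|a^2-b^2|$ for $a,b\ge0$.
\end{proof}

\appendix
\section{Appendix}

\begin{lem}\label{lem:null}
Let $O\subset\cW$ be open.

(i) Fix $k$. A Borel set which meets every line parallel to $e_k$ in a countable set is negligible. This applies to $\{V\in O:f(V)=c(V),\ \partial_kf(V)\ne0\}$ if $f$ is real-analytic and $c$ is continuous and constant in the direction $e_k$.

(ii) If the common zero set $Z$ of countably many real-analytic functions on $O$ has empty interior, then it is negligible.
\end{lem}

\begin{proof}
For (i), we condition on all the variables in \eqref{eq:V} except $g_k$, whose law has no atoms. In the example, the points of the set on such a line are simple zeros of $f-c$, so they are isolated.

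For (ii), let $V\in Z$. One of the functions, say $f$, does not vanish identically on a ball centered at $V$ and contained in $O$. Its Taylor series at $V$ is therefore non-zero. As the $e_k$ span a dense subspace of $\cW$, some iterated partial derivative of $f$ does not vanish at $V$. Taking one of minimal order, we find a multi-index $a$ and an integer $k$ such that $\partial^af(V)=0$ and $\partial_k\partial^af(V)\ne0$. So $Z$ is covered by countably many sets of the type considered in (i).
\end{proof}

\end{document}
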